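# Partial regularity of minimizing $W^{s,p}$-harmonic maps for all exponents and all targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizing $W^{s,p}$-harmonic maps into any closed manifold are Hölder continuous outside a closed $\mathcal H^{n-sp}$-null set, for all $0<s<1<p<\infty$ with $sp\le n$. If $sp$ is not an integer, the singular set has Minkowski dimension at most $n-sp-\zeta$, with $\zeta>0$ independent of the target. For $p\le2$ we prove a monotonicity formula and the dimension bound $n-\lfloor sp\rfloor-1$, and we show that this bound is optimal for non-integer $sp$. We also prove the conjectured Hölder continuity of solutions of fractional $p$-Laplace systems.

## 1. Introduction

Let $n\ge1$, $0<s<1$ and $1<p<\infty$. Let $\mathcal N\subset\mathbb R^N$ be a compact smooth submanifold without boundary, not necessarily connected. Write
$$\Delta f=f(x)-f(y),\qquad d\nu=\frac{dx\,dy}{|x-y|^{n+sp}},\qquad Q(A)=(A\times\mathbb R^n)\cup(\mathbb R^n\times A),$$
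$$E(f;A)=\int_{Q(A)}|\Delta f|^p\,d\nu .$$
A map $u:\mathbb R^n\to\mathcal N$ is a *minimizer* in an open set $\Omega$ if, for every ball $B\Subset\Omega$, we have $E(u;B)<\infty$ and $E(u;B)\le E(w;B)$ for all $w:\mathbb R^n\to\mathcal N$ equal to $u$ outside $B$. This includes the minimizing $W^{s,p}$-harmonic maps of [V].

### Known results

For the local energy $\int|\nabla u|^p$, the singular set of a minimizer has dimension at most $n-\lfloor p\rfloor-1$ (Hardt–Lin [HL]; see also Luckhaus [L]). In the fractional case, continuity is automatic for $sp>n$. For $sp\le n$ the following is known.

* **The case $sp=n$.** Mazowiecka and Schikorra [MaS] proved Hölder continuity of minimizers into general targets.
* **The case $p=2$.** Partial regularity is known for $s=\frac12$ (Millot–Sire [MS]), for $n=1$ and general targets (Millot–Sire–Yu [MSY]), and for spheres (Millot–Pegon–Schikorra [MPS]). For spheres, minimizers are smooth outside a set of dimension at most $n-2$. The recent estimates of Kim, Nowak and Sire [KNS] concern spheres, with $p=2$ or $sp=n$.
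* **The case $p\ne2$, $sp<n$.** The best result I know is due to Vincent [V]. It gives Hölder continuity outside a set $\Sigma$ with $\mathcal H^{n-sp-\zeta}(\Sigma)=0$, under two hypotheses: $n-\delta<sp<n$ for a small $\delta$, and $\pi_0(\mathcal N)=\dots=\pi_{\lambda-2}(\mathcal N)=0$ for an integer $\lambda>\max\{p,2\}$.

### New results

We remove both hypotheses of [V] and strengthen its conclusion.

**Theorem 1.** *Let $sp\le n$ and $k=\lfloor sp\rfloor$. There is $\alpha=\alpha(n,s,p)>0$ such that every minimizer in $\Omega$, into any $\mathcal N$, belongs to $C^{0,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$ for a relatively closed set $\Sigma$ with the following properties.*

**(a)** *$\mathcal H^{n-sp}(\Sigma)=0$.*

**(b)** *If $sp$ is not an integer, there is $\zeta=\zeta(n,s,p)\in(0,n-sp)$ such that compact subsets of $\Sigma$ have upper Minkowski dimension less than $n-sp-\zeta$. In particular $\mathcal H^{n-sp-\zeta}(\Sigma)=0$. If $sp=k<n$ and $\pi_0(\mathcal N)=\dots=\pi_{k-1}(\mathcal N)=0$, the same holds with $\zeta=\zeta(n,s,p,\mathcal N)$.*

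**(c)** *If $p\le2$ and $sp<n$, then $\dim_{\mathcal H}\Sigma\le n-k-1$. If also $n=k+1$, then $\Sigma$ is locally finite.*

**(d)** *For every $p$ and every non-integer $sp<n$, there are a target and a minimizer for which $\mathcal H^{n-k-1}(\Sigma)>0$ for any such $\Sigma$. Thus (c) is optimal when $sp\neq1$.*

Part (c) rests on a monotonicity formula for $1<p\le 2$ (Theorem 11). The existence of such a formula for $p\ne2$ is raised as an open question in [V]. I do not know whether (c) holds for $p>2$, or whether the topological hypothesis in the integer case of (b) can be dropped.

For the unconstrained problem, put $J(\xi)=|\xi|^{p-2}\xi$ and
$$\langle\mathcal Lv,\varphi\rangle=\iint J(\Delta v)\cdot\Delta\varphi\,d\nu,\qquad \operatorname{Tail}(v;B_R(x_0))=\Big(R^{sp}\int_{|y-x_0|>R}\frac{|v(y)|^{p-1}\,dy}{|y-x_0|^{n+sp}}\Big)^{\frac1{p-1}}.$$
We write $(f)_B$ for the mean of $f$ over $B$.

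**Theorem 2.** *There is $\alpha_0=\alpha_0(n,s,p)>0$ with the following property. Let $v\in W^{s,p}_{\rm loc}(\Omega;\mathbb R^N)$ satisfy $\int|v|^{p-1}(1+|y|)^{-n-sp}dy<\infty$ and $\mathcal Lv=0$ in $\Omega$. Then, for concentric balls $B_R\subset B_{4R}\Subset\Omega$,*
$$R^{\alpha_0}[v]_{C^{0,\alpha_0}(B_R)}\le C(n,s,p)\Big((|v|^p)_{B_{4R}}^{1/p}+\operatorname{Tail}(v;B_R)\Big).$$

This proves the conjecture stated in [V]. The integrability assumption is the usual one that makes the equation meaningful. The question was also asked by Behn, Diening, Nowak and Scharle [BDNS], who proved local boundedness. Hölder continuity was known for $N=1$ [DKP], hence for $p=2$, and for $sp>n-\delta$ [V].

### Methods and conventions

Theorem 2 uses Caffarelli's idea of shrinking a ball that contains the image [C, CD], together with De Giorgi's iteration. The gluing lemma of Section 3 is a fractional version of Luckhaus's lemma [L]. It averages over translated grids, as in Federer–Fleming's deformation theorem and [BM], and uses a device related to the opening of maps in [BL]. The blow-up strategy comes from [HKL, HL, L, V]. Section 6 adapts Gehring's argument. Section 7 combines Schoenberg's embedding [Sch] with the Caffarelli–Silvestre extension [CS] and Federer's dimension reduction.

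All maps are Borel representatives. Set
$$e_f(x)=\int_{\mathbb R^n}\frac{|f(x)-f(y)|^p}{|x-y|^{n+sp}}\,dy,\qquad \mu_f(A)=\int_Ae_f,\qquad \Theta_f(x,r)=r^{sp-n}\mu_f(B_r(x)).$$
Then $\mu_f(A)\le E(f;A)\le2\mu_f(A)$. We write $[f]^p=E(f;\mathbb R^n)$. Constants $C$ depend on $n,s,p$, and on $\mathcal N$ when a target is involved, unless we say otherwise.

We use the standard Sobolev, Poincaré, Rellich and Campanato theorems. We also use the following consequence of the Fubini property of $W^{s,p}$ and Morrey's inequality on balls of radius $\tau$ in $\mathbb R^j$. If $0\le j<sp\le n$ and $\tau>0$, then
$$\int_{\mathbb R^{n-j}}\|F(\cdot,x'')\|^p_{L^\infty(\mathbb R^j)}\,dx''\le C\big(\tau^{sp-j}[F]^p+\tau^{-j}\|F\|_{L^p}^p\big).\tag{1.1}$$

## 2. Fractional $p$-Laplace systems

**Lemma 3.** *There is $\varepsilon_1=\varepsilon_1(n,s,p)\in(0,\frac12]$ with the following property. Suppose that $|v|\le1$ on $\mathbb R^n$, $E(v;B_1)<\infty$, and $\mathcal Lv=f$ in $B_1$ with $|f|\le\varepsilon_1$. Then $|v-c|\le1-\varepsilon_1$ a.e. in $B_{1/2}$, for some $c\in\mathbb R^N$ with $|c|\le1$.*

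*Proof.* Steps 1 and 2 use only $|f|\le1$. Fix $\eta\in C_c^\infty(B_1;[0,1])$ with $\eta=1$ on $B_{1/2}$. For $0<\delta\le1$ and $t\ge0$ put
$$W=|v|^2-1+\delta\eta,\qquad G_t=\{W>t\},\qquad q=\max\{1,p/2\},\qquad g=(W-t)_+^q .$$
Note that $q<p$, $0\le g\le1$ and $G_t\subset\operatorname{supp}\eta$.

*Step 1: a level set inequality.* We claim that
$$\int g\,(e_v-2|f|)\le C\delta^p|G_t|.\tag{2.1}$$
The function $gv$ lies in $W^{s,p}(\mathbb R^n)$ and has compact support in $B_1$, so it is an admissible test function. We have the identity
$$2J(\Delta v)\cdot\Delta(gv)=(g(x)+g(y))|\Delta v|^p+I,\qquad I=|\Delta v|^{p-2}\,\Delta g\;\Delta(|v|^2),$$
with $I=0$ where $\Delta v=0$.

To bound $I$ from below, assume by symmetry that $W(x)\ge W(y)$. Then $I<0$ only if $x\in G_t$ and $\Delta(|v|^2)<0$. In that case put $D=\delta|\Delta\eta|$. Since $0\le\Delta W=\Delta(|v|^2)+\delta\Delta\eta$, both $\Delta W$ and $|\Delta(|v|^2)|$ are at most $D$.

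If $p\le2$, then $\Delta g\le D$ and $|\Delta(|v|^2)|\le D^{p-1}(2|\Delta v|)^{2-p}$, so $|I|\le2D^p$. If $p>2$, then $\Delta g\le q\,g(x)^{(p-2)/p}D$, and Young's inequality gives
$$|I|\le q\big(g(x)|\Delta v|^p\big)^{\frac{p-2}p}D^2\le\tfrac12g(x)|\Delta v|^p+CD^p.$$
Hence, for all $x,y$,
$$2J(\Delta v)\cdot\Delta(gv)\ge\tfrac12(g(x)+g(y))|\Delta v|^p-C\delta^p|\Delta\eta|^p\big(1_{G_t}(x)+1_{G_t}(y)\big).$$
Since $e_\eta$ is bounded, integration against $\nu$ gives (2.1).

*Step 2: De Giorgi iteration.* Fix $\vartheta\in(0,1)$ such that $\|F\|_{L^{p/\vartheta}}\le C[F]$ for all $F$ supported in $B_1$. Apply this to $(W-t-d)_+$, where $0<d\le1$, and then use (2.1):
$$d^p|G_{t+2d}|^\vartheta\le C\int_{G_{t+d}}(1+e_v)\le Cd^{-q}|G_t|.$$
Thus $Y_j=|G_{t+d(1-2^{-j})}|$ satisfies $Y_{j+1}^\vartheta\le C4^{pj}d^{-2p}Y_j$. By the usual lemma on fast geometric convergence, there is $c_1>0$ such that, with $\sigma=2p/(1-\vartheta)$,
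$$|G_t|\le c_1d^\sigma\quad\Longrightarrow\quad|G_{t+d}|=0.\tag{2.2}$$

*Step 3: a dichotomy.* Let $\kappa>0$ be a small constant. Suppose first that $e_v(x_0)<\kappa$ for some $x_0\in B_1$, and let $c=v(x_0)$. Then $\int_{B_1}|v-c|^p\le C\kappa$. Apply (2.2) to $(v-c)/2$, with $\delta=1$ and $t=d=1/32$. The corresponding set $G_t$ lies in $B_1\cap\{|v-c|^2>1/8\}$, so $|G_t|\le C\kappa$. We fix $\kappa=\kappa(n,s,p)$ so small that (2.2) applies. Then $|v-c|\le\frac12$ a.e. in $B_{1/2}$.

Otherwise $e_v\ge\kappa$ on $B_1$. If $|f|\le\kappa/4$, then (2.1) gives
$$|G_{t+d}|\le C\delta^pd^{-q}|G_t|.$$
Fix an integer $M$ with $M(p-q)>\sigma$. Apply this inequality $M$ times, starting at $t=0$, with $d=\delta/(4M)$. For $\delta=\delta(n,s,p)$ small enough we get
$$|G_{\delta/4}|\le C\delta^{M(p-q)}\le c_1(\delta/4)^\sigma.$$
By (2.2), $|G_{\delta/2}|=0$. So $|v|^2\le1-\delta/2$ a.e. in $B_{1/2}$, and we take $c=0$. The lemma follows with $\varepsilon_1=\min\{\kappa,\delta\}/4$. ∎

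*Proof of Theorem 2.* By [BDNS, Theorem 1.2 and Remark 1.3], solutions satisfy
$$\|v\|_{L^\infty(B_{2R})}\le C(|v|^p)^{1/p}_{B_{4R}}+C\operatorname{Tail}(v;B_{2R}).$$
Center at any point of $B_R$, rescale and normalize. It then suffices to prove $\operatorname{osc}_{B_r}v\le Cr^{\alpha_0}$ when $\mathcal Lv=0$ in $B_1$, $|v|\le1$ in $B_1$, and $\operatorname{Tail}(v;B_1)\le1$.

Put $\lambda=1-\varepsilon_1$. For constants $H\ge1$ and $\tau\le\frac14$ chosen below, we construct vectors $c_j$ with
$$|v-c_j|\le\lambda^j\ \text{ a.e. in }B_{\tau^j},\qquad \operatorname{Tail}(v-c_j;B_{\tau^j})^{p-1}\le H\lambda^{j(p-1)}.\tag{2.3}$$
Take $c_0=0$. Given $c_j$, let $\hat v(x)=\lambda^{-j}(v(2\tau^{j+1}x)-c_j)$ and $\tilde v=\hat v\,1_{B_{1/(2\tau)}}$. Then $|\tilde v|\le1$ and $\mathcal L\tilde v=f$ in $B_1$, where
$$f(x)=2\int_{|y|>1/(2\tau)}\frac{J(\hat v(x))-J(\hat v(x)-\hat v(y))}{|x-y|^{n+sp}}\,dy,\qquad |f|\le C\tau^{sp}(1+H).$$
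If this bound is at most $\varepsilon_1$, Lemma 3 gives $c_{j+1}$ with $|c_{j+1}-c_j|\le\lambda^j$ and $|v-c_{j+1}|\le\lambda^{j+1}$ in $B_{\tau^{j+1}}$. Moreover $|v-c_{j+1}|\le2\lambda^j+|v-c_j|1_{\{|y|\ge\tau^j\}}$ and $\lambda\ge\frac12$. Hence
$$\operatorname{Tail}(v-c_{j+1};B_{\tau^{j+1}})^{p-1}\le C_*(1+\tau^{sp}H)\lambda^{(j+1)(p-1)},$$
with $C_*=C_*(n,s,p)\ge1$.

Choose $H=2C_*$, and then $\tau$ so small that $\tau^{sp}H\le1$ and $C\tau^{sp}(1+H)\le\varepsilon_1$. This closes the induction. The theorem follows from (2.3) with $\alpha_0=\log\lambda/\log\tau$. ∎

## 3. A gluing lemma for arbitrary targets

From now on $sp\le n$ and $k=\lfloor sp\rfloor$. Thus $k-1<sp<k+1$.

**Lemma 4.** *If $|\Phi(x)-\Phi(y)|\le L(x)|x-y|$ for all $x,y\in D$, then*
$$\int_{D\times D}|\Delta(f\circ\Phi)|^p\,d\nu\le C\int_DL(x)^{sp}\,e_f(\Phi(x))\,dx.$$

*Proof.* For $t\in2^{\mathbb Z}$ let $g(X,t)=t^{-n}\int_{B_{2t}(X)}|f(X)-f(Z)|^pdZ$. Then $\sum_tt^{-sp}g(X,t)\le Ce_f(X)$. If $t/2<|X-Y|\le t$, averaging over $Z\in B_t(X)$ gives
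$$|f(X)-f(Y)|^p\le C(g(X,t)+g(Y,t)).$$
Use this with $X=\Phi(x)$ and $Y=\Phi(y)$. By symmetry, the integral in question is at most
$$C\sum_t\int_Dg(\Phi(x),t)\int_{|x-y|>t/(2L(x))}\frac{dy}{|x-y|^{n+sp}}\,dx .$$
The inner integral equals $C(L(x)/t)^{sp}$. ∎

### Two periodic maps

Let $X_j$ be the set of points of $\mathbb R^n$ with at most $j$ non-integer coordinates, and let $X_{-1}=\emptyset$. For $z\in\mathbb R^n$ put
$$c_i=\lfloor z_i\rfloor+\tfrac12,\qquad d_i=|z_i-c_i|=\operatorname{dist}(z_i,\mathbb Z+\tfrac12).$$
Let $m(z)$ be the $(k+1)$-st smallest of the numbers $d_1,\dots,d_n,\frac12$. The function $m$ is $\mathbb Z^n$-periodic and $1$-Lipschitz. Also $|\{z\in[0,1)^n:m<t\}|\le Ct^{k+1}$. Since $sp<k+1$,
$$\int_{[0,1)^n}m^{-sp}\,dz<\infty.\tag{3.1}$$

Let $\phi_1,\phi_2$ be the odd functions given for $t\ge0$ by $\phi_1(t)=\min\{t,\frac12\}$ and $\phi_2(t)=\min\{(t-\frac12)_+,\frac12\}$. Outside the null set $\{m=0\}$ define maps $R$ and $S$ by
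$$R_i(z)=c_i+\phi_1\Big(\frac{z_i-c_i}{m(z)}\Big),\qquad S_i(z)=c_i+\phi_2\Big(\frac{z_i-c_i}{m(z)}\Big).$$
The points $z,R(z),S(z)$ lie in a common closed cell of the lattice $\frac12\mathbb Z^n$. Moreover,
$$|R(z)-R(z')|+|S(z)-S(z')|\le C|z-z'|/m(z).\tag{3.2}$$
To see this, first freeze the value $m\in(0,\frac12]$. Each formula is then continuous across integer values of $z_i$, and is $1/m$-Lipschitz in $z_i$. Next, $|\phi_j(t/m)-\phi_j(t/m')|\le|m-m'|/\max\{m,m'\}$, because $\phi_j$ is odd, $1$-Lipschitz, and constant on $[1,\infty)$. These two facts give (3.2).

The key property of the two maps is
$$R(z)\in X_k,\qquad\text{and}\qquad R(z)\in X_{k-1}\ \text{ or }\ S(z)\in\tfrac12\mathbb Z^n.\tag{3.3}$$
Indeed, at most $k$ indices have $d_i<m$, and $R_i\in\mathbb Z$ whenever $d_i\ge m/2$. If $R(z)\notin X_{k-1}$, then exactly $k$ indices have $d_i<m/2$, and for them $S_i=c_i$. All other indices have $d_i\ge m$, and for them $S_i\in\mathbb Z$.

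### Random grids

Let $0<\ell\le\frac18$ and $h=\ell/\sqrt n$. Let $a$ be uniformly distributed in $[0,1)^n$, and write $\mathbb E$ for the expectation. Put
$$R_a(x)=h\big(a+R(x/h-a)\big),\qquad S_a(x)=h\big(a+S(x/h-a)\big),\qquad L_a(x)=\frac1{m(x/h-a)}.$$
Given an $\ell^{-1}$-Lipschitz function $\eta:\mathbb R^n\to[0,1]$, define
$$\Phi_a(x)=x+\eta(x)(R_a(x)-x).$$
Then $|\Phi_a(x)-x|\le\ell/2$, and $|\Phi_a(x)-\Phi_a(y)|\le CL_a(x)|x-y|$ by (3.2). Let $D^\ell$ denote the open $\ell$-neighborhood of $D$.

**Lemma 5.** *With $C=C(n,s,p)$, every $g\ge0$ and every Borel set $D$ satisfy*
$$\mathbb E\int_DL_a^{sp}\,g\circ\Phi_a\le C\int_{D^\ell}g.\tag{3.4}$$
*If $\eta=0$ outside $D$, then for every $a$,*
$$\mu_{f\circ\Phi_a}(D)\le C\int_{D^\ell}L_a^{sp}\,e_f\circ\Phi_a.\tag{3.5}$$

*Proof.* By periodicity and Fubini's theorem, the left side of (3.4) equals
$$\int_{[0,1)^n}m(z)^{-sp}\int_Dg\big(x+h\eta(x)(R(z)-z)\big)\,dx\,dz.$$
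For fixed $z$, the argument of $g$ is the identity plus a $\frac12$-Lipschitz map, and it sends $D$ into $D^\ell$. Change variables and use (3.1).

For (3.5), Lemma 4 handles the pairs in $D^\ell\times D^\ell$. If $x\in D$ and $y\notin D^\ell$, then $\Phi_a(y)=y$ and $|\Phi_a(x)-y|\le\frac32|x-y|$. These pairs contribute at most $C\int_De_f\circ\Phi_a$. ∎

For a radius $\rho$ write $A_j=\{x:\big||x|-\rho\big|<j\ell\}$. We call the radii $\rho=1+(8i-4)\ell$, $1\le i\le\lfloor1/(8\ell)\rfloor$, *admissible*. Their annuli $A_4$ are disjoint subsets of $B_2\setminus B_1$. So for any measure $\mu$ there is an admissible radius with
$$\mu(A_4)\le16\ell\,\mu(B_2).\tag{3.6}$$

**Lemma 6 (gluing).** *Given $\ell$ and $\Lambda$, there is $\varepsilon>0$ with the following property. Let $\rho$ be admissible, and let $u,v:\mathbb R^n\to\mathcal N$ satisfy $\mu_u(A_4)+\mu_v(A_4)\le\Lambda$ and $\int_{A_4}|u-v|^p\le\varepsilon$. Then there is $w:\mathbb R^n\to\mathcal N$ with $w=v$ in $B_{\rho-2\ell}$, $w=u$ outside $B_{\rho+2\ell}$, and*
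$$\mu_w(A_2)\le C\Big(\mu_u(A_4)+\mu_v(A_4)+\ell^{-sp}\int_{A_4}|u-v|^p\Big).\tag{3.7}$$
*The constant $C$ does not depend on $\ell$ or $\Lambda$.*

*Proof.* Take $\eta=1$ on $A_1$ and $\eta=0$ outside $A_2$. Let $\chi_0$ be the multilinear interpolation of the values of $1_{B_\rho}$ on the lattice $h(a+\frac12\mathbb Z^n)$. Put $\chi=\chi_0\circ S_a$. Then $\chi=1$ for $|x|\le\rho-\ell$, and $\chi=0$ for $|x|\ge\rho+\ell$. By (3.2), $|\Delta\chi|\le\min\{1,CL_a(x)|x-y|/\ell\}$, so $e_\chi\le C\ell^{-sp}L_a^{sp}$.

Define
$$\tilde w=\chi\,(v\circ\Phi_a)+(1-\chi)\,(u\circ\Phi_a).$$
This map has the required values outside $A_2$, and
$$|\Delta\tilde w|\le|\Delta(u\circ\Phi_a)|+|\Delta(v\circ\Phi_a)|+|\Delta\chi|\,|u-v|(\Phi_a(x)).$$
By Lemma 5 and Markov's inequality, $\tilde w$ satisfies (3.7) with probability at least $\frac34$.

Fix $\delta_0>0$ such that the nearest point projection $\pi$ onto $\mathcal N$ is smooth and Lipschitz on the closed $\delta_0$-neighborhood of $\mathcal N$. We show that, with probability at least $\frac12$, $\tilde w$ takes its values in this neighborhood a.e. Then $w=\pi\circ\tilde w$ proves the lemma for a suitable $a$.

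Where $\chi\in\{0,1\}$ we have $\tilde w\in\mathcal N$. Where $0<\chi(x)<1$, property (3.3) gives
$$\Phi_a(x)=R_a(x)\in A_2\cap h(a+X_{k-1}).$$
For $k=0$ this cannot happen, so let $k\ge1$.

Let $F=\xi(v-u)$, where $\xi$ is an $\ell^{-1}$-Lipschitz cutoff equal to $1$ on $A_2$ and to $0$ outside $A_3$. Then $\|F\|_{L^p}^p\le\varepsilon$ and $[F]^p\le C(\Lambda+\ell^{-sp}\varepsilon)$. Apply (1.1) with $j=k-1$, for each choice of $j$ coordinate directions. Choosing first $\tau$ and then $\varepsilon$ small, we can make the measure of
$$Z=\{x''\in\mathbb R^{n-j}:\|F(\cdot,x'')\|_{L^\infty}>\delta_0\}$$
as small as we like. The lattice $h(a''+\mathbb Z^{n-j})$ meets $Z$ with probability at most $h^{j-n}|Z|$. So, with probability at least $\frac12$, the essential supremum of $|F|$ on every $j$-plane of $h(a+X_{k-1})$ is at most $\delta_0$.

The points at which $|F|$ exceeds its essential supremum on some coordinate $j$-plane through that point form a null set in $\mathbb R^n$. By (3.4), the preimage of this set under $\Phi_a$ is null for a.e. $a$. Hence, with probability at least $\frac12$, we have $|u-v|(\Phi_a(x))\le\delta_0$ for a.e. $x$ with $0<\chi(x)<1$. This proves the claim. ∎

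## 4. Caccioppoli inequality and compactness

Suppose that $u$ in Lemma 6 is a minimizer in $B_2$. Put $D=B_{\rho+2\ell}$ and $D'=D\setminus A_2$. Comparison with $w$ gives
$$E(u;D)\le2\mu_w(A_2)+\int_{D'\times D'}|\Delta v|^pd\nu+2\int_{D'\times D^c}|v(x)-u(y)|^pd\nu.\tag{4.1}$$
Define
$$T(u)=\inf_{b\in\mathbb R^N}\int_{\mathbb R^n}\frac{|u(y)-b|^p}{(1+|y|)^{n+sp}}\,dy .$$

**Lemma 7.** *For all $\theta,\Lambda>0$ there is $C_{\theta,\Lambda}$ such that every minimizer in $B_2$ with $\mu_u(B_2)\le\Lambda$ satisfies*
$$\mu_u(B_1)\le\theta\mu_u(B_2)+C_{\theta,\Lambda}T(u).$$

*Proof.* Replace the optimal $b$ by a nearest point of $\mathcal N$. This increases the integral defining $T(u)$ by a factor of at most $2^p$. Choose $\rho$ by (3.6), and take $v\equiv b$. If $T(u)$ is below a threshold depending on $\ell$ and $\Lambda$, then Lemma 6 and (4.1) give
$$\mu_u(B_1)\le C\ell\mu_u(B_2)+C_\ell T(u).$$
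Fix $\ell$ with $C\ell\le\theta$. If $T(u)$ is above the threshold, the assertion follows from $\mu_u(B_1)\le\Lambda$. ∎

**Lemma 8.** *Let $u_i$ be minimizers in $B_{R_i}$, with $R_i\to\infty$ and $\limsup_i\mu_{u_i}(B_R)<\infty$ for every $R$. Then a subsequence converges a.e. to a minimizer $u$ in $\mathbb R^n$, and along it $e_{u_i}\to e_u$ in $L^1_{\rm loc}$.*

*Proof.* By Rellich's theorem and Fatou's lemma, we may assume that $u_i\to u$ a.e., where $u$ has finite energy in every ball. Let $v:\mathbb R^n\to\mathcal N$ equal $u$ outside $B_1$, with $E(v;B_1)<\infty$. We claim that
$$\limsup_iE(u_i;B_1)\le E(v;B_1).\tag{4.2}$$
Pass to a subsequence realizing the upper limit. Fix $\ell$, and let $\Lambda$ bound $\mu_{u_i}(B_2)+\mu_v(B_2)$ for large $i$. Along a further subsequence, one admissible radius satisfies (3.6) for all the measures $\mu_{u_i}+\mu_v$. Since $\int_{A_4}|u_i-v|^p\to0$, Lemma 6 applies for large $i$. By (4.1) and dominated convergence on $D'\times D^c$,
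$$\limsup_iE(u_i;D)\le E(v;D)+C\Lambda\ell.$$
On $Q(D)\setminus Q(B_1)$ we have $\Delta v=\Delta u$, so Fatou's lemma lets us remove this set from both sides. Letting $\ell\to0$ proves (4.2).

By (4.2) and Fatou's lemma, $E(u;B_1)\le E(v;B_1)$. Taking $v=u$ gives $E(u_i;B_1)\to E(u;B_1)$. By Scheffé's lemma, $|\Delta u_i|^p\to|\Delta u|^p$ in $L^1(Q(B_1),\nu)$. The same argument applies to every ball after rescaling. ∎

## 5. Small energy regularity and proof of Theorem 1(a)

Let $\Pi(\xi)$ be the orthogonal projection onto $T_\xi\mathcal N$. For $\varphi\in C_c^\infty(B;\mathbb R^N)$ with $B\Subset\Omega$, the variation $\pi(u+t\varphi)$ gives $\langle\mathcal Lu,\Pi(u)\varphi\rangle=0$. Also $|(\mathrm{Id}-\Pi(\xi))(\xi-\xi')|\le C|\xi-\xi'|^2$ for $\xi,\xi'\in\mathcal N$. Using this at both $\xi=u(x)$ and $\xi=u(y)$, we obtain
$$|\langle\mathcal Lu,\varphi\rangle|=|\langle\mathcal Lu,(\mathrm{Id}-\Pi(u))\varphi\rangle|\le C\int|\varphi|\,e_u.\tag{5.1}$$
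Put $\gamma=\frac p2\min\{\alpha_0,s\}$.

**Proposition 9.** *There is $\varepsilon_0=\varepsilon_0(n,s,p,\mathcal N)>0$ with the following property. If $u$ is a minimizer in $B_{2r}(x_0)$ and $\Theta_u(x_0,2r)<\varepsilon_0$, then $\Theta_u(x,t)\le C(t/r)^\gamma$ for all $x\in B_r(x_0)$ and $t\le r$.*

*Proof.* We first show that there are $j_0\in\mathbb N$ and $\lambda_0>0$ such that, for every minimizer in $B_{2^{j_0}}$ and every $0<\lambda\le\lambda_0$,
$$\Theta_u(0,2^j)\le2^{j\gamma}\lambda\ \text{ for }1\le j\le j_0\quad\Longrightarrow\quad\Theta_u(0,1)\le\lambda.\tag{5.2}$$
If not, there are counterexamples $u_i$ with $j_0=i$ and $\lambda=\lambda_i\to0$. Put $v_i=\lambda_i^{-1/p}(u_i-(u_i)_{B_2})$.

For $R=2^j$ with $1\le j\le i$, we have $\Theta_{v_i}(0,R)\le R^\gamma$. Poincaré's inequality and a telescoping sum of means give the first of the bounds
$$(|v_i|^p)_{B_R}\le CR^\gamma,\qquad\int_{|y|>R}\frac{|v_i(y)|^p}{|y|^{n+sp}}\,dy\le CR^{\gamma-sp}.\tag{5.3}$$
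For the second, the integral is at most $C(e_{v_i}(x)+R^{-sp}|v_i(x)|^p)$ for every $x\in B_R$, and we average over $x$.

Since $\gamma<sp$, Rellich's theorem and (5.3) give a subsequence converging a.e. and in $L^p((1+|y|)^{-n-sp}dy)$. The limit $v$ has finite energy in every ball and satisfies (5.3) for all $R=2^j$, $j\ge1$.

The functions $J(\Delta v_i)$ are bounded in $L^{p/(p-1)}(Q(B_R),\nu)$ and converge a.e. Hence they converge weakly to $J(\Delta v)$. By (5.1),
$$|\langle\mathcal Lv_i,\varphi\rangle|\le C\lambda_i^{1/p}\int|\varphi|e_{v_i}\to0 .$$
So $\mathcal Lv=0$ in $\mathbb R^n$. Theorem 2, (5.3) and Hölder's inequality give $[v]_{C^{0,\alpha_0}(B_R)}\le CR^{\gamma/p-\alpha_0}$. Letting $R\to\infty$ shows that $v$ is constant.

It follows that $T(u_i)=\lambda_iT(v_i)=o(\lambda_i)$. Lemma 7, with $\theta=2^{-n-\gamma-1}$ and $\Lambda=1$, gives $\mu_{u_i}(B_1)\le\frac12\lambda_i+o(\lambda_i)$. This contradiction proves (5.2).

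Now let $x\in B_r(x_0)$. If $\varepsilon_0$ is small, then $\Theta_u(x,2^{-j}r)\le2^{-j\gamma}\lambda_0$ for $0\le j\le j_0$, by inclusion of balls. By (5.2), rescaled, and induction, the same holds for all $j$. ∎

Define
$$\Sigma=\Sigma(u)=\{x\in\Omega:\ \Theta_u(x,r)\ge\varepsilon_0\text{ whenever }B_r(x)\Subset\Omega\}.$$
By Proposition 9, $\Omega\setminus\Sigma$ is open. By the Poincaré inequality and Campanato's theorem, $u\in C^{0,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$ with $\alpha=\gamma/p$.

For $g\in L^1_{\rm loc}$ and $0\le d<n$, the set where $\limsup_{r\to0}r^{-d}\int_{B_r(x)}|g|>0$ is $\mathcal H^d$-null [EG, §2.4.3]. Taking $g=e_u$ and $d=n-sp$ proves Theorem 1(a). ∎

## 6. Proof of Theorem 1(b)

Let $\mathcal H^\beta_\infty(Z)$ be the infimum of $\sum r_i^\beta$ over all covers of $Z$ by open balls of radii $r_i$. We say that a measure $\mu$ has property $(N_\beta)$ in an open set $O$, with constants $\kappa,K>0$, if
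$$\mu(B_r(x))\le2^{-n-1}\mu(B_{2r}(x))+K\mu(B_{2r}(x)\setminus Z)$$
whenever $B_{2r}(x)\Subset O$ and $Z$ is a Borel set with $\mathcal H^\beta_\infty(Z)<\kappa r^\beta$.

**Lemma 10.** *Let $0<n-sp<\beta\le n$. If $\mu_u$ has property $(N_\beta)$ in $O\subset\Omega$, then compact subsets of $\Sigma\cap O$ have upper Minkowski dimension less than $n-sp-\zeta$. Here $\zeta\in(0,n-sp)$ depends only on $n,s,p,\beta,\kappa,K$.*

*Proof.* By covering and rescaling, we may assume $B_4\Subset O$ and consider $\Sigma\cap B_{1/2}$. We may also assume $\mu_u(B_4)>0$. Let $\mu$ be the restriction of $\mu_u$ to $B_4$, normalized to have mass $1$. Define the open sets
$$U_t=\{x:\ \mu(B_r(x))>tr^\beta\text{ for some }r>0\}.$$
Fix $M\ge3^\beta$ with $15^\beta/M<\kappa$. Let $\rho\le2$ and $t\ge2^\beta$.

For $x\in U_t\cap B_\rho$, choose $r=r_x$ as in the definition of $U_t$ and larger than half the supremum of all such radii. Then
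$$r\le t^{-1/\beta},\qquad\mu(B_r(x))>tr^\beta,\qquad\mu(B_R(x))\le tR^\beta\quad\text{for }R\ge2r.\tag{6.1}$$
In particular $B_{2r}(x)\subset U_{t/M}$, since $B_r(x)\subset B_{3r}(y)$ for $y\in B_{2r}(x)$.

Let $Z=B_{2r}(x)\cap U_{Mt}$. Each $y\in Z$ is the center of a ball with $\mu(B_\tau(y))>Mt\tau^\beta$. We must have $\tau<r$, since otherwise $B_\tau(y)\subset B_{3\tau}(x)$ contradicts (6.1). Vitali's covering lemma therefore gives
$$\mathcal H^\beta_\infty(Z)\le\frac{5^\beta\mu(B_{3r}(x))}{Mt}<\kappa r^\beta .$$
By (6.1), $\mu(B_{2r}(x))\le2^n\mu(B_r(x))$, so the first term on the right of $(N_\beta)$ can be absorbed. Using (6.1) again,
$$\mu(B_{10r}(x))\le10^\beta\mu(B_r(x))\le K'\mu(B_{2r}(x)\setminus U_{Mt}),\qquad K'=2\cdot10^\beta K.$$

Apply Vitali's lemma to the balls $B_{2r_x}(x)$. With $\rho'=\rho+2t^{-1/\beta}$, we get
$$\mu(U_{Mt}\cap B_\rho)\le\mu(U_t\cap B_\rho)\le K'\mu\big((U_{t/M}\cap B_{\rho'})\setminus U_{Mt}\big).$$
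Adding $K'\mu(U_{Mt}\cap B_\rho)$ to both sides gives
$$\mu(U_{Mt}\cap B_\rho)\le\frac{K'}{K'+1}\,\mu(U_{t/M}\cap B_{\rho'}).$$
Iterate along $t=M^{2j}t_0$, with $t_0$ so large that the increments $2t^{-1/\beta}$ have sum at most $1$. This gives $\mu(U_t\cap B_1)\le C't^{-\sigma}$ for all $t>0$, where $\sigma=\sigma(\beta,\kappa,K)>0$.

Finally, take $P$ disjoint balls of radius $r<\frac12$ centered in $\Sigma\cap B_{1/2}$. Each has $\mu$-measure at least $cr^{n-sp}$, where $c=\varepsilon_0/\mu_u(B_4)$. Hence each lies in $U_t\cap B_1$ for $t=3^{-\beta}c\,r^{n-sp-\beta}$. It follows that
$$P\le C''r^{-(n-sp)+\sigma(\beta-n+sp)},$$
with $C''$ independent of $r$. Take $\zeta=\frac12\min\{\sigma(\beta-n+sp),\,n-sp\}$. ∎

### Non-integer $sp$

We prove $(N_{n-k})$ in $\Omega$, with constants depending only on $n,s,p$. Since $n-k>n-sp$, Lemma 10 then gives (b).

Rescale so that $B_{2r}(x)=B_2$, and choose $\rho$ by (3.6) for $\mu_u$. Take $\eta=1$ on $B_\rho$ and $\eta=0$ outside $D=B_{\rho+\ell}$. The map $u\circ\Phi_a$ takes values in $\mathcal N$ and equals $u$ outside $D$. By minimality and (3.5),
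$$\mu_u(B_1)\le C\int_{D^\ell}L_a^{sp}\,e_u\circ\Phi_a.\tag{6.2}$$
The skeleton $h(a+X_k)$ meets a given ball of radius $t$ with probability at most $C(t/h)^{n-k}$. So if $\mathcal H^{n-k}_\infty(Z)<\kappa$, with $\kappa=\kappa(n,\ell)$ small, the skeleton avoids $Z$ with probability at least $\frac12$.

For such $a$, the map $\Phi_a$ sends $B_\rho$ into $B_2\setminus Z$, by (3.3). It also sends $D^\ell\setminus B_\rho$ into $A_4$. Thus in (6.2) we may replace $e_u$ by $e_u1_{A_4\cup(B_2\setminus Z)}$. Integrating over these $a$ and using (3.4) gives
$$\mu_u(B_1)\le C\ell\mu_u(B_2)+C\mu_u(B_2\setminus Z),\qquad C=C(n,s,p).$$
Choosing $\ell$ with $C\ell\le2^{-n-1}$ proves $(N_{n-k})$.

### Integer $sp=k<n$

We first prove a universal energy bound. Increasing $N$ if necessary, assume $N\ge k+1$. Fix a cube containing the $1$-neighborhood of the convex hull of $\mathcal N$.

We use the following result ([HL, Lemma 6.1]; see also [BPV]). If $\pi_0(\mathcal N)=\dots=\pi_{k-1}(\mathcal N)=0$, there are a compact Lipschitz polyhedron $Y$ of dimension $N-k-1$, disjoint from $\mathcal N$, and a locally Lipschitz retraction $P$ of the cube minus $Y$ onto $\mathcal N$, with $|\nabla P|\le C/\operatorname{dist}(\cdot,Y)$. In particular,
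$$|P(\xi)-P(\xi')|\le C\min\{1,|\xi-\xi'|/\operatorname{dist}(\xi,Y)\}.$$

Let $3\delta_1=\min\{1,\operatorname{dist}(\mathcal N,Y)\}$. For $b\in\mathbb R^N$ with $|b|<\delta_1$, put
$$P_b(\xi)=P\big(\xi-\min\{1,\operatorname{dist}(\xi,\mathcal N)/\delta_1\}\,b\big).$$
This is the identity on $\mathcal N$. Fix $q$ with $sp<q<\min\{p,k+1\}$, so that $\operatorname{dist}(\cdot,Y)^{-q}$ is locally integrable. Write $\mathbb E_b$ for the average over $b$. For $\xi,\xi'$ in the convex hull of $\mathcal N$,
$$\mathbb E_b|P_b(\xi)-P_b(\xi')|^p\le\begin{cases}C|\xi-\xi'|^p&\text{if }\operatorname{dist}(\xi,\mathcal N)\le\delta_1,\\ C|\xi-\xi'|^q&\text{in all cases.}\end{cases}\tag{6.3}$$

Let $B_2\Subset\Omega$, and choose $\rho$ by (3.6) for $\mu_u$. Put
$$t(x)=\tfrac12\min\{\ell,(\rho-|x|)_+\},\qquad v(x)=\frac1{|B_1|}\int_{B_1}u(x+t(x)z)\,dz .$$
Then $P_b\circ v=u$ outside $B_\rho$. The maps $x\mapsto x+t(x)z$ are uniformly bi-Lipschitz, so Jensen's inequality gives $\mu_v(A_1)\le C\mu_u(A_2)$.

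For $x\in B_\rho$, boundedness of $u$ gives $|\Delta v|\le C\min\{1,|x-y|/t(x)\}$. By (6.3) and $q>sp$,
$$\mathbb E_b\,e_{P_b\circ v}(x)\le Ct(x)^{-sp}.$$
If $\operatorname{dist}(v(x),\mathcal N)>\delta_1$, then $\delta_1^p\le|v(x)-u(x)|^p\le Ct(x)^{sp}e_u(x)$, so the last bound is at most $Ce_u(x)$. Otherwise the first case of (6.3) gives the bound $Ce_v(x)$. Thus $\mathbb E_b\,e_{P_b\circ v}$ is at most $C(e_u+e_v)$ on $B_\rho\cap A_1$, and at most $C\ell^{-sp}$ on $B_\rho\setminus A_1$. Minimality now gives
$$\mu_u(B_1)\le C\ell\mu_u(B_2)+C\ell^{-sp}.$$

Fixing $\ell$ small and rescaling, we get $\Theta_u(x,r)\le\frac12\Theta_u(x,2r)+C$ whenever $B_{2r}(x)\Subset\Omega$. By iteration, every point of $\Omega$ has a neighborhood $O$ in which all balls satisfy $\Theta_u\le2C+1$. So Lemma 7 applies to the rescaled balls of $O$, with $\Lambda=\Lambda(n,s,p,\mathcal N)$.

Taking $b=u(x)$ in the definition of $T$ shows that $T(u)\le Ce_u(x)$ for every $x\in B_2$. If $\mathcal H^n_\infty(Z)<1$, then $|B_2\setminus Z|\ge\frac12|B_2|$, and hence $T(u)\le C\mu_u(B_2\setminus Z)$. Lemma 7 therefore gives $(N_n)$ in $O$, and Lemma 10 completes the proof of (b). ∎

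## 7. Monotonicity and proof of Theorem 1(c)

In this section $p\le2$, so $0<sp<2$. There are a real separable Hilbert space $\mathsf H$ and a map $\iota:\mathbb R^N\to\mathsf H$ with
$$\|\iota(a)-\iota(b)\|^2=|a-b|^p.\tag{7.1}$$
This is Schoenberg's embedding [Sch]. For $p=2$ take the identity. For $p<2$ take $\iota(a)=c\,(e^{ia\cdot\xi}-1)$ in $L^2(\mathbb R^N,|\xi|^{-N-p}d\xi;\mathbb C)$. Then (7.1) holds for a suitable $c$, by scaling and rotation invariance. Thus the $W^{s,p}$ energy of $u$ is the quadratic $H^{sp/2}$ energy of $\iota\circ u$.

For $X=(x,z)\in\mathbb R^n\times(0,\infty)$, let $\mathcal P(x,z)=c\,z^{sp}|X|^{-n-sp}$, normalized to have integral $1$ in $x$. For bounded $f$ put $f^e(\cdot,z)=\mathcal P(\cdot,z)*f$. Write $d\mathsf m=z^{1-sp}dX$. Let $B_r^+(x_0)$ be the upper half-ball centered at $(x_0,0)$. Define
$$U=(\iota\circ u)^e,\qquad \Xi_u(x_0,r)=r^{sp-n}\int_{B_r^+(x_0)}|\nabla U|^2\,d\mathsf m .$$

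We first check that $\Xi_u\le C\Theta_u$. We have $\int\nabla\mathcal P\,dx=0$ and $|\nabla\mathcal P|\le C\mathcal P/z$. Put $\varpi=(z/(z+|x-y|))^{sp/2}$. Since $\int\mathcal P(x-y,z)\varpi^{-1}dy=C$, the Cauchy–Schwarz inequality and (7.1) give
$$|\nabla U(x,z)|^2\le Cz^{-2}\int\mathcal P(x-y,z)\,\varpi\,|\Delta u|^p\,dy.$$
Integrating in $z$ yields $\int_0^\infty z^{1-sp}|\nabla U|^2dz\le Ce_u(x)$, as required.

We use two standard facts about this extension ([CS], [CRS, §7], [MPS, §2]). Let $f$ be bounded and real valued, with $\int_{Q(B)}|\Delta f|^2d\nu<\infty$ for all balls $B\Subset\Omega$.

* **Trace inequality.** The function $f^e$ has trace $f$. If $B_{2r}\Subset\Omega$, then $\int_{B_r\times B_r}|\Delta f|^2d\nu\le C\int_{B_{2r}^+}|\nabla f^e|^2d\mathsf m$.
* **Dirichlet principle.** Let $B_r\Subset\Omega$, and let $V\in H^1(B_r^+,d\mathsf m)$ equal $f^e$ near the spherical part of $\partial B_r^+$. Let $g$ be the trace of $V$ on $B_r$, extended by $f$. Then, with $c_*=c_*(n,sp)>0$,
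$$\int_{B_r^+}\big(|\nabla V|^2-|\nabla f^e|^2\big)d\mathsf m\ge c_*\int_{Q(B_r)}\big(|\Delta g|^2-|\Delta f|^2\big)d\nu.$$

Both facts extend to $\mathsf H$-valued maps by summing over an orthonormal basis.

**Theorem 11.** *Let $1<p\le2$, and let $u$ be a minimizer in $\Omega$. If $0<r<R$ and $B_R(x_0)\Subset\Omega$, then, with $\varrho=|X-(x_0,0)|$,*
$$\Xi_u(x_0,R)-\Xi_u(x_0,r)=2\int_{B_R^+(x_0)\setminus B_r^+(x_0)}\varrho^{sp-n}|\partial_\varrho U|^2\,d\mathsf m .$$

*Proof.* Take $x_0=0$. Let $\varphi\in C_c^\infty([0,R))$ be constant near $0$, and put $\Psi_t(X)=(1+t\varphi(|X|))X$. For small $|t|$ this is a diffeomorphism of the closed half-space.

The trace of $U\circ\Psi_t^{-1}$ is $\iota\circ u\circ\Psi_t^{-1}$, and $u\circ\Psi_t^{-1}$ is a competitor for $u$ in $B_R$. By the Dirichlet principle, (7.1) and minimality, $\int_{B_R^+}|\nabla(U\circ\Psi_t^{-1})|^2d\mathsf m$ is minimal at $t=0$. Changing variables and differentiating in $t$ gives
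$$\int\Big[\big((n-sp)\varphi+\varrho\varphi'\big)|\nabla U|^2-2\varrho\varphi'|\partial_\varrho U|^2\Big]d\mathsf m=0.$$
Let $I(r)$ and $I_0(r)$ be the integrals of $|\nabla U|^2$ and $|\partial_\varrho U|^2$ over $B_r^+$ with respect to $\mathsf m$. Both are absolutely continuous. Letting $\varphi\to1_{[0,r]}$, we get $rI'-(n-sp)I=2rI_0'$ for a.e. $r$. This says that $(r^{sp-n}I)'=2r^{sp-n}I_0'$, and we integrate. ∎

*Proof of Theorem 1(c).* The trace inequality and boundedness of $u$ give $\Theta_u(x_0,r)\le C\,\Xi_u(x_0,4r)+C$. By Theorem 11, this stays bounded as $r\to0$. So Lemma 8 applies to $u_i=u(x_0+r_i\,\cdot)$ for any $r_i\to0$. We call a limit $u_*$ a *tangent map* at $x_0$. It is a minimizer in $\mathbb R^n$, and it has three further properties.

1. *It is $0$-homogeneous.* By monotonicity, $\Xi_{u_i}(0,R)-\Xi_{u_i}(0,r)\to0$ for all $0<r<R$. The extensions satisfy $\nabla U_i\to\nabla U_*$ pointwise, by dominated convergence. Theorem 11 and Fatou's lemma give $\partial_\varrho U_*=0$. Taking traces and using that $\iota$ is injective proves the claim.

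2. *If $x_i\in\Sigma(u_i)$ and $x_i\to x$, then $x\in\Sigma(u_*)$.* This follows from $e_{u_i}\to e_{u_*}$ in $L^1_{\rm loc}$. Consequently, for every $t>0$,
$$\mathcal H^t_\infty(\Sigma(u_*)\cap\overline{B_1})\ge\limsup_i\mathcal H^t_\infty(\Sigma(u_i)\cap\overline{B_1}).$$

3. *If $u$ is $0$-homogeneous and invariant under translations by a subspace $V$, then $u_*$ is invariant under $V+\mathbb Rx_0$.* Invariance under $V$ is clear. For the new direction, pass to the limit in the identity $u_i(x+\tau x_0)=u_i(x/(1+r_i\tau))$.

Suppose that $\mathcal H^t(\Sigma(u))>0$ for some $t>n-k-1$. For $\mathcal H^t$-a.e. $x_0\in\Sigma$ we have $\limsup_{r\to0}r^{-t}\mathcal H^t_\infty(\Sigma\cap B_r(x_0))>0$ [F, 2.10.19]. By property 2, some tangent map at such a point has a singular set of positive $\mathcal H^t$ measure.

Repeat this step with the tangent map. As long as the subspace $V$ of invariance constructed so far has dimension at most $n-k-1$, it is $\mathcal H^t$-null, so we can choose the next point outside $V$. By properties 1 and 3, we reach a minimizer whose singular set is nonempty and invariant under a subspace of dimension $n-k\ge n-sp$. This contradicts (a). Hence $\dim_{\mathcal H}\Sigma\le n-k-1$.

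Finally, let $n=k+1$, and suppose that points $x_i\in\Sigma\setminus\{x_0\}$ converge to $x_0\in\Omega$. Blow up with $r_i=|x_i-x_0|$. By properties 1 and 2, the singular set of the tangent map contains a ray. Since $n-sp\le1$, this again contradicts (a). ∎

## 8. Proof of Theorem 1(d)

**The case $k=0$.** Take $\mathcal N=\{\pm1\}$ and $u=\operatorname{sign}x_1$. This map has locally finite energy because $sp<1$. Its minimality is that of the half-space for the fractional perimeter [CRS]. We recall the calibration proof [Cb].

Every competitor $w$ in a ball $B$ satisfies $|\Delta w|^p\ge2^{p-1}\operatorname{sign}(x_1-y_1)\Delta w$, with equality for $w=u$. By oddness of the kernel, the integral of $\operatorname{sign}(x_1-y_1)\Delta(w-u)$ over $Q(B)\cap\{|x-y|>\epsilon\}$ with respect to $\nu$ is zero. Letting $\epsilon\to0$ gives $E(w;B)\ge E(u;B)$. The map $u$ is discontinuous along a hyperplane.

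**The case $k\ge1$.** Here $k<sp<k+1\le n$. Write $x=(x',x'')\in\mathbb R^{k+1}\times\mathbb R^{n-k-1}$ and $\omega(x)=x'/|x'|$. Since $e_\omega\le C|x'|^{-sp}$, we have $E(\omega;B_1)<\infty$.

Let $v$ be the unique minimizer of $E(\cdot\,;B_1)$ among all $\mathbb R^{k+1}$-valued maps equal to $\omega$ outside $B_1$. Projection onto the unit ball shows that $|v|\le1$. By Theorem 2, $v$ is continuous in $B_1$. By uniqueness, $v$ is $O(k+1)$-equivariant. Hence $v=\phi(|x'|,x'')\,\omega$ with $|\phi|\le1$.

The map $v$ does not vanish identically in $B_1$. Otherwise its equation would give $\int_{|y|>1}\omega(y)|x-y|^{-n-sp}dy=0$ for $x\in B_1$. But reflection in $\{y_1=0\}$ shows that the first component of this integral is positive when $x_1>0$. So $|\phi|\ge c>0$ on some nonempty open set $O\Subset\{(r,x''):r>0,\ r^2+|x''|^2<1\}$.

Choose a smooth embedded closed curve $\Gamma\subset\mathbb R\times(0,\infty)$ containing $[-1,1]\times\{1\}$. For $h>0$ put
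$$\mathcal N_h=\{(t\xi,\,h\tau\xi):(t,\tau)\in\Gamma,\ \xi\in\mathbb S^k\}\subset\mathbb R^{2k+2}.$$
This is an embedded copy of $\mathbb S^1\times\mathbb S^k$, and the map $(v,h\omega)$ takes values in it. By the direct method, there is a minimizer $u_h=(t_h\xi_h,h\tau_h\xi_h)$ of $E(\cdot\,;B_1)$ among $\mathcal N_h$-valued maps equal to $(\omega,h\omega)$ outside $B_1$.

Its first component $v_h=t_h\xi_h$ satisfies
$$E(v_h;B_1)\le E((v,h\omega);B_1)\longrightarrow E(v;B_1)\qquad(h\to0).$$
By uniform convexity of $L^p(\nu)$, it follows that $v_h-v\to0$ in $W^{s,p}(\mathbb R^n)$. Apply (1.1) with $j=k<sp$, after cutting off and flattening the spheres $\{|x'|=r\}\times\{x''\}$ in finitely many charts. For small $h$, we get $|v_h-v|\le c/2$ a.e. on these spheres, for a set of $(r,x'')\in O$ of positive measure.

Suppose that $u_h$ were continuous on the closed disc $\{|x'|\le r\}\times\{x''\}$ bounded by one of these spheres. On the sphere, $v_h/|v_h|$ is homotopic to $\pm\omega$, so it has degree $\pm1$. Also $t_h$ does not vanish there, so it has constant sign. Thus $\xi_h$ has degree $\pm1$ on the sphere and extends continuously to the disc, which is impossible.

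Hence almost every such disc meets $\Sigma$. The projection of $\Sigma$ to the $x''$ variables therefore has positive measure, or is nonempty if $n=k+1$. This gives $\mathcal H^{n-k-1}(\Sigma)>0$. ∎
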